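\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\parskip\medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\con}{\leftrightarrow}
\newcommand{\lnk}{\Leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dx}{\mathrm dx}

\begin{document}

\title{Polynomial correlation length and the mixing time of the barely supercritical random geometric graph}
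\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study percolation just above the critical point in every dimension $d\ge3$. For the random geometric graph, and for bond and site percolation on $\Z^d$, we prove that large clusters become locally unique at a scale which is at most a power of the inverse distance to the critical point. This gives a polynomial upper bound on the correlation length and a polynomial rate in the Grimmett--Marstrand theorem. We then consider the giant component of the random geometric graph on a torus of volume $n$, with a radius $r$ that may exceed the critical radius $r_g$ by as little as $n^{-c}$. We show that the lazy random walk mixes on a time scale between $(r-r_g)^{-c}n^{2/d}$ and $(r-r_g)^{-C}n^{2/d}$, and that on this scale it has the spectral gap and the total variation profile of Brownian motion on the torus. In particular there is no cutoff.
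\end{abstract}

\section{Introduction}

This paper concerns the random geometric graph just above the radius at which its giant component appears, and the random walk on that component. Throughout, $d\ge3$.

\begin{definition}[Random geometric graph]
The vertices of $G$ form a Poisson process of intensity $1$ on the $d$-dimensional torus of side $n^{1/d}$, and its edges join the pairs at Euclidean distance at most $r=r(n)$. Its largest component is $L_1(G)$. We let $r_g$ be the infimum of the radii for which the same graph on $\R^d$ has an infinite component.
\end{definition}

\begin{definition}[Mixing and relaxation times]
Let $P$ be the transition matrix of the lazy simple random walk on $L_1(G)$, and $\pi$ its invariant law. For $\vartheta\in(0,1)$, let $\tmix(\vartheta)$ be the least $t$ with $\max_xd_{\rm TV}(P^t(x,\cdot),\pi)\le\vartheta$. Let $\trel$ be the inverse of the spectral gap of $P$. We write $t_{\rm BM}(\vartheta)$ for the mixing time of standard Brownian motion on $\R^d/\Z^d$.
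\end{definition}

For fixed $r>r_g$, both $\tmix$ and $\trel$ have order $n^{2/d}$. This was shown by Kiwi, Martinez and Mitsche~\cite{KMM} and by Haaland and \v Sarkovi\'c~\cite{HS}. Our first theorem allows $r$ to approach $r_g$ polynomially fast.

\begin{theorem}\label{thm:mix}
There are $c,C>0$, depending only on $d$, with the following property. If $n^{-c}\le r(n)-r_g\le1$, then there are deterministic numbers $D_n$ with
\[
c\,(r-r_g)^C\le D_n\le C\,(r-r_g)^c
\]
such that, for every $\vartheta\in(0,1)$, in probability as $n\to\infty$,
\[
\frac{D_n\,\trel}{n^{2/d}}\to\frac1{2\pi^2}\qquad\text{and}\qquad\frac{D_n\,\tmix(\vartheta)}{n^{2/d}}\to t_{\rm BM}(\vartheta).
\]
\end{theorem}

The proofs in~\cite{KMM,HS}, like most arguments in the supercritical phase, start from blocks which are so large that they typically contain exactly one large cluster. The main work of this paper is to bound the size of such blocks. We do this for three models at once.

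\begin{definition}[Grain models]
Let $\omega$ be a Poisson process of \emph{grains} in $\R^d$ of one of the following kinds:
\begin{enumerate}
\item closed unit balls, whose centres have intensity $\lambda$;
\item edges of $\Z^d$, each with intensity $\lambda$;
\item crosses formed by the $2d$ closed half-edges at a vertex of $\Z^d$, each with intensity $\lambda$.
\end{enumerate}
A \emph{chain} is a sequence of grains in which consecutive ones intersect, and \emph{clusters} are the classes of grains joined by chains. We write $X\con Y$ if the sets $X$ and $Y$ intersect or meet a common cluster. The grains with centre in $V$ form $\omega_V$, and ``in $V$'' means that only $\omega_V$ is used. The critical intensity for an unbounded cluster is $\lambda_c$.
\end{definition}

The first model is the rescaled random geometric graph, with $\lambda=(r/2)^d$. The other two are bond and site percolation with $p=1-e^{-\lambda}$. Put $\La_R(x)=x+[-R,R]^d$ and $\La_R=\La_R(0)$.

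\begin{definition}[Good points]\label{def:good}
For $m<R$, let $N_x(m,R)$ be the number of clusters in $\La_{R+1}(x)$ that meet both $\La_m(x)$ and $\partial\La_R(x)$. The point $x$ is \emph{$R$-good} if $N_x(R,3R)=1$ and $\La_{R/4}(x)\con\partial\La_{4R}(x)$. The one cluster counted is its \emph{crossing cluster}. Let $L=L(\lambda)$ be the least positive even integer $R$ with $\PP(0\text{ is $R$-good})>1-u_0$, and $L=\infty$ if there is none. Here $u_0=u_0(d)>0$ is a sufficiently small constant.
\end{definition}

We fix any $\lambda_{\max}>\lambda_c$. Constants may depend on $d$ and $\lambda_{\max}$.

\begin{theorem}\label{thm:L}
In each of the three models there is $C$ such that
\[
L(\lambda)\le C(\lambda-\lambda_c)^{-C}\qquad\text{for all }\lambda\in(\lambda_c,\lambda_{\max}].
\]
\end{theorem}

\begin{corollary}\label{cor:xi}
There are $c,C>0$ such that the following hold for all $t\ge1$.
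\begin{enumerate}
\item[(a)] For $\lambda\in(\lambda_c,\lambda_{\max}]$, the origin lies in a bounded cluster meeting $\partial\La_t$ with probability at most $C\exp(-c(\lambda-\lambda_c)^Ct)$.
\item[(b)] The critical intensity of the slab $\R^2\times[-t,t]^{d-2}$ is at most $\lambda_c+Ct^{-c}$.
\item[(c)] For bond percolation with $p<p_c$, we have $\PP(0\con\partial\La_t)\le C\exp(-c(p_c-p)^Ct)$.
\end{enumerate}
In particular the correlation length of bond percolation satisfies $\xi_p\le C|p-p_c|^{-C}$ on both sides of $p_c$.
\end{corollary}

That $L(\lambda)$ is finite for $\lambda>\lambda_c$ goes back to Grimmett and Marstrand~\cite{GM}; see Penrose and Pisztora~\cite{PP} for the continuum. The correlation length is expected to diverge as a power, and polynomial bounds are classical in the plane. For general $d\ge3$ the best bounds in the literature that we know of are those of Duminil-Copin, Kozma and Tassion~\cite{DKT} for bond percolation. They are $\xi_p\le\exp(C|p-p_c|^{-2})$, and $C/\sqrt{\log t}$ in place of $Ct^{-c}$ in (b).

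An essential input for us is the gluing inequality conjectured by Kozma and Nitzan~\cite{KN}, who showed that it rules out percolation at $p_c$. It was proved in 2026. We use the hypergraph form in~\cite{OAI}, whose introduction describes the earlier proofs reported by Leder and by Bou-Rabee; see also~\cite{BR,Gou}. The renormalisation in~\cite{KN} uses fully open seeds, whose cost is exponential, so it does not give polynomial bounds.

Near-critical mixing times of Erd\H os--R\'enyi graphs were found by Ding, Lubetzky and Peres~\cite{DLP}. Gu, Hutchcroft and Li~\cite{GHL} study the near-critical diffusivity in high dimensions. Quantitative homogenisation at a fixed supercritical parameter is developed in~\cite{AD,AV}, and its dependence on the contrast of a medium is the subject of~\cite{AK}. We do not determine any exponent, and we do not identify $D_n$ with the diffusion constant of the infinite cluster.

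\section{Proof overview and preliminary results}

Write $N=N_0$, and put
\[
a_1(m,R)=\PP(N(m,R)\ge1)=\PP(\La_m\con\partial\La_R),\qquad a_2(m,R)=\PP(N(m,R)\ge2).
\]
We prove that connection probabilities keep decaying until the scale $L$ is reached.

\begin{proposition}\label{prop:key}
There are $c,C>0$ such that $a_1(1,t)\le Ct^{-c}$ whenever $\lambda\in[\lambda_c,\lambda_{\max}]$ and $1<t<L(\lambda)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
The origin lies in an unbounded cluster with probability at least $c(\lambda-\lambda_c)$. This is the mean-field bound; see~\cite{AB,Men} for the lattice and~\cite{DRT} for balls. So $c(\lambda-\lambda_c)\le Ct^{-c}$ for all $1<t<L(\lambda)$.
\end{proof}

If the decay in Proposition~\ref{prop:key} fails, there is a scale $\rho$ such that, for all $K$, a box of radius $\rho/K$ is connected to distance $\rho$ with probability at least $K^{-\eps}$. We then show that the gluing inequality holds for boxes of radius $\rho/K$ in place of points, with a loss which is a small power of $K$. For $K=\rho$ this is easy. By induction we bring $K$ down to a constant, at which point good blocks can be built directly.

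The induction step has three parts. First, gluing with a loss implies local uniqueness, by a block version of the arguments of Aizenman, Kesten and Newman~\cite{AKN} and Cerf~\cite{Cerf}. Second, we remove the loss by making many attempts in nested shells. The shells and relays follow~\cite[Lemma~10]{KN}, but our relays have polynomial cost, and we condition only on a sparse random set of shells.

Third, we need two boxes to be connected within a region comparable to their distance, whereas uniqueness only connects them in a much larger region. For this we look at a scale at which nearby boxes first become connected. There, many pairs of disjoint connected sets must run alongside each other. This is only possible if the two-point function is large.

Theorem~\ref{thm:L} shows that $L_1(G)$ is roughly isometric to a lattice torus, with constants that are small powers of $n$. In Section~\ref{sec:mix} we turn the resulting crude bounds into asymptotics. We apply the Efron--Stein inequality to the corrector, in the spirit of Gloria and Otto~\cite{GO}. For $d\ge3$ a supremum bound on the dual problem gains a fixed power of $n$, which beats all the losses.

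Notation: Unless stated otherwise, distances and diameters are in the $\ell_\infty$ norm. A cluster is identified with the union of its grains. The constants $c,C$ may change from line to line. Every grain is connected and lies within distance $1$ of its centre. It also contains a point of the grid $\mathbb G$, which is $d^{-1}\Z^d$ for balls and $\Z^d$ otherwise. We use the symmetries of $\Z^d$ and Harris's inequality for Poisson processes throughout.

We will often condition on part of $\omega$. An \emph{environment} consists of a bounded Borel set $V$ and a finite deterministic family of compact \emph{frozen} sets. Chains and clusters are then formed from $\omega_V$ and the frozen sets. The environment is \emph{free} on a set if that set lies in $V$ and meets no frozen set.

\begin{theorem}[Gluing inequality]\label{thm:KN}
In any environment, for compact sets $X,T$ and a finite non-empty set of points $Q$,
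\[
\PP(X\con T)\ge\PP(X\con Q)\min_{q\in Q}\PP(q\con T).
\]
\end{theorem}

Indeed, \cite[Section~2]{OAI} proves that $\PP(o\con Q,\,o\con T)\ge\PP(o\con Q)\min_{q\in Q}\PP(q\con T)$ for a node $o$ and node sets $Q,T$ of a finite hypergraph whose hyperedges are independently open, with arbitrary probabilities. For the lattice models, take as objects the possible grains, the frozen sets, $X$, $T$ and the points of $Q$. Use a node for each object and for each intersecting pair of objects. Each object is the hyperedge of the nodes that involve it, and it is always open unless it is a grain. For balls, round the centres to a fine grid. Almost surely this does not change the intersection pattern once the mesh is small enough.

The next lemma is routine, and is proved with Corollary~\ref{cor:xi} in Appendix~\ref{app}.

\begin{lemma}\label{lem:ren}
If $R\ge2$ and $x,y$ are $R$-good points at distance at most $R/2$, then their crossing clusters are connected in $\La_{5R}(x)$. If $L<\infty$, then $0$ is $100^kL$-good with probability at least $1-\exp(-2^k)$ for all $k\ge0$, and $\R^2\times[-5L,5L]^{d-2}$ contains an unbounded cluster. Moreover $L(\lambda_c)=\infty$.
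\end{lemma}

So at $\lambda_c$, Proposition~\ref{prop:key} holds for every $t>1$. Coupling the two intensities in $\La_{t+1}$ gives
\begin{equation}\label{eq:holder}
a_1(1,t)\le Ct^{-c}+C(\lambda-\lambda_c)t^d\qquad(t>1,\ \lambda\ge\lambda_c).
\end{equation}

\section{Gluing at a mesoscopic scale}\label{sec:glue}

We choose constants in the following order. First $\alpha$ is small, and $\eta=\alpha^8$. Next $\gamma$ is small in terms of $\alpha$, and $\nu$ is small in terms of $\gamma$. Then $K_1$ is large. Finally $\eps\in(0,\nu]$ is so small that
\begin{equation}\label{eq:eps}
1-K_1^{-2\eps}\le K_1^{-2d2^d}.
\end{equation}
Until the proof of Proposition~\ref{prop:key}, the constants $c,C$ do not depend on these choices.

\begin{definition}[Flat scales]
A power of two $\rho$ is \emph{flat} if $a_1(\rho/K,\rho)\ge K^{-\eps}$ for all $K\in\{2,4,\dots,\rho\}$.
\end{definition}

Fix $\lambda\in[\lambda_c,\lambda_{\max}]$ and a flat $\rho\ge K_1$. For a power of two $K\in[K_1,\rho]$, put
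\[
s=\rho/K,\qquad a=K^{-\eps},\qquad B_x=\La_s(x),\qquad B_A=\bigcup_{x\in A}B_x .
\]
The points of $2s\Z^d$ are called \emph{sites}. Note that $a_1(s,R)\ge a\ge K^{-\nu}$ for all $s<R\le\rho$.

\begin{definition}[Induction hypothesis]
We say that $\mathrm H(K)$ holds if the following two statements do.
\begin{enumerate}
\item[(H1)] Let $A\subset\La_{K\rho}$ be a set of sites. Take an environment that is free on $A+\La_{100s}$, and compact sets $X,T$ disjoint from $A+\La_{100s}$. If $\kappa\ge K^{-3\eta}$ and $\PP(B_x\con T)\ge\kappa$ for all $x\in A$, then
\[
\PP(X\con T)\ge K^{-\eta}\kappa\,\PP(X\con B_A)-1/K .
\]
\item[(H2)] $\E(N(s,3s)-K^\eta)_+\le K^{-\eta}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:base}
$\mathrm H(\rho)$ holds.
\end{lemma}

\begin{proof}
Here $s=1$, and $N(1,3)\le|\mathbb G\cap\La_5|$ gives (H2). For (H1), let $Q=\mathbb G\cap(A+\La_3)$. A grain meeting $B_x$ contains a point of $\mathbb G\cap\La_3(x)$, so $X\con B_A$ implies $X\con Q$. With probability at least $c$, all points of $\mathbb G\cap\La_3(x)$ lie in one cluster in $\La_5(x)$. By Harris's inequality, $\PP(q\con T)\ge c\kappa$ for all $q\in Q$. Now apply Theorem~\ref{thm:KN}.
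\end{proof}

From here until Proposition~\ref{prop:end} we assume $\mathrm H(K)$. Covering $\partial\La_t$ by boxes $B_x$ and using (H2) gives the following. If $t\ge10s$ and $V$ contains the $5s$-neighbourhood of $\partial\La_t$, then
\begin{equation}\label{eq:cover}
\E\,\#\{\text{clusters in $V$ of diameter $>6s$ that meet }\partial\La_t\}\le C(t/s)^{d-1}K^\eta .
\end{equation}

\begin{lemma}\label{lem:join}
Let $m\in2s\Z$ with $1000s\le m\le\rho/2$, and put $Z=K^\eta m/s$. In an environment free on $\La_{8m}$, any compact sets $X,Y$ disjoint from $\La_{8m}$ satisfy
\[
\PP(X\con Y)\ge Z^{-C}\,\PP(X\con\La_m)\,\PP(Y\con\La_m)-C/K .
\]
\end{lemma}

\begin{proof}
We first show that if $x\in\Z^d$, the environment is free on $\La_{500s}(x)$, and $X,Y$ avoid this box, then
\begin{equation}\label{eq:join}
\PP(X\con Y)\ge K^{-9\eta}\,\PP(X\con B_x)\,\PP(Y\con B_x)-2/K .
\end{equation}
Take $x=0$, and let $\xi$ be the configuration in $\La_{400s}\setminus\La_{200s}$. Let $E$ be the event that some $q\in\mathbb G\setminus\La_{100s}$ has $\PP(B_0\con q\text{ in }\La_{400s}\mid\xi)\ge K^{-3\eta}$. It is increasing in $\xi$. If $B_0\con\partial\La_{350s}$, then $B_0$ is joined in $\La_{400s}$ to one of the clusters of $\xi$ counted in~\eqref{eq:cover} with $t=300s$. Hence $a\le\PP(E)+CK^{-2\eta}$, and so $\PP(E)\ge K^{-\eta}$.

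On $E$, freeze $\xi$ and apply (H1) with $A=\{0\}$ and $T=\{q\}$. This gives
\[
\PP(X\con q\mid\xi)\ge K^{-4\eta}\,\PP(X\con B_0\mid\xi)-1/K,
\]
and the same for $Y$. Harris's inequality, used first given $\xi$ and then in $\xi$, yields~\eqref{eq:join}.

Now let $k\in s\Z\cap[m,2m]$. The box $B_0$ is joined in $\La_{k+1}$ to a given face of $\La_k$ with probability at least $a/2d$. So some $y\in s\Z^d\cap\La_k$ with $y_1=k$ has $\PP(B_0\con B_y\text{ in }\La_{k+1})\ge Z^{-C}$. By reflection, the same bound holds for $B_{2ke_1}$ and $B_y$ in $\La_{k+1}(2ke_1)$.

Some site $x\in\La_m$ has $\PP(X\con B_x)\ge Z^{-C}\PP(X\con\La_m)$. Go from $x$ to $w=(3m,\dots,3m)$ by one such double step in each coordinate direction. Each of the $2d$ single steps has length at least $m$, so~\eqref{eq:join} applies with the next box as $Y$. We get $\PP(X\con B_w)\ge Z^{-C}\PP(X\con\La_m)-C/K$. The same holds for $Y$, and we conclude by~\eqref{eq:join} at $w$.
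\end{proof}

\begin{lemma}\label{lem:twoarm}
There is $C_0=C_0(d)$ such that $a_2(m,R)\le(K^\eta m/s)^{C_0}(s/R)^{1/20}$ for $s\le m<R\le\rho$.
\end{lemma}

\begin{proof}
Put $Z=K^\eta m/s$ and $\theta=(s/R)^{1/20}\ge K^{-1/20}$. After adjusting $C_0$, we may assume that $m\in2s\Z$, $m\ge1000s$ and $Z^{C_0}\theta\le1$. Then $R/m$ is large. Let $t=10m$, and consider the $k\asymp(R/t)^d$ points $z\in5t\Z^d\cap\La_{R/8}$.

The \emph{core} of $z$ is the configuration in $\La_t(z)$. The \emph{terminals} of $z$ are the clusters in $\La_{2t}(z)\setminus\La_t(z)$ that meet both $\partial\La_{t+1}(z)$ and $\partial\La_{2t-1}(z)$. Any chain from the core to $\partial\La_{2t-1}(z)$ passes through a terminal. By~\eqref{eq:cover}, the mean number of terminals is at most $Z^d$. Call $z$ \emph{usable} if it has at most $1/\theta$ terminals.

Let $\PP'$ be the law given everything outside the cores. For distinct terminals $X,Y$ of $z$, put $E_{XY}=\{X\con Y\text{ in }\La_{2t}(z)\}$ and
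\[
g_z=\mathbf 1\{z\text{ usable}\}\sum_{\{X,Y\}}\big(\PP'(E_{XY})-\mathbf 1_{E_{XY}}\big).
\]
Under $\PP'$, this is a centred function of the core of $z$, and $|g_z|\le\theta^{-2}$. A \emph{boundary cluster} is a cluster in $\La_{R/2+1}$ that meets $\partial\La_{R/2}$. Let $F_z$ be the number of boundary clusters containing a terminal of $z$. We bound $\sum_z\E[g_zF_z]$ from both sides.

\emph{Lower bound.} Every cluster counted by $F_z$ contains one that is counted when the core of $z$ is removed. So $F_z$ is decreasing in this core. The same is true of $F_z^{XY}\le F_z$, the count obtained after declaring $X$ and $Y$ joined. The two counts agree on $E_{XY}$, so Harris's inequality gives
\[
\E'\big[(\PP'(E_{XY})-\mathbf 1_{E_{XY}})F_z\big]\ge\PP'(E_{XY})\,\E'[F_z-F_z^{XY}].
\]
The difference on the right equals $1$ when $X$ and $Y$ lie in distinct boundary clusters.

If $N_z(m,R)\ge2$, then $z$ has terminals $X,Y$ in distinct boundary clusters, each joined to $\La_m(z)$ in $\La_{2t}(z)$. We discard two events, each of probability at most $\theta Z^d$. The first is that $z$ is not usable. The second is that some terminal is joined to $\La_m(z)$ in $\La_{2t}(z)$ although this has $\PP'$-probability less than $\theta$. Outside these events, Lemma~\ref{lem:join} gives $\PP'(E_{XY})\ge Z^{-C}\theta^2-C/K\ge\theta^3$, provided $C_0$ is large. Therefore
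\[
\E[g_zF_z]\ge\theta^3\big(a_2(m,R)-2\theta Z^d\big).
\]

\emph{Upper bound.} For a cluster $\cC$ in $\La_{R/2+1}$, let $J(\cC)$ be the number of usable $z$ with a terminal in $\cC$, and let $g(\cC)$ be the sum of their $g_z$. Then $\sum_zg_zF_z=\sum_\cC g(\cC)$, summed over the boundary clusters with $J(\cC)\ge1$. By~\eqref{eq:cover} at radius $R/4$, the mean number of these clusters is at most $C(R/s)^{d-1}K^\eta\le CkZ^d\theta^{20}$.

Under $\PP'$, explore the cluster $\cC$ of a given terminal by revealing, one at a time, the cores of those $z$ that have a terminal in the part found so far. This finds all of $\cC$. The partial sums of the $g_z$ over the usable $z$ revealed form a martingale. Doob's inequality on dyadic ranges of $J$ gives $\E'[g(\cC)^2/J(\cC)]\le C\theta^{-4}\log(2k)$. We sum this over the at most $k/\theta$ terminals of usable points. Each $\cC$ appears at least $J(\cC)$ times, so $\E\sum_\cC g(\cC)^2\le Ck\theta^{-5}\log(2k)$.

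By Cauchy--Schwarz and $k\le\theta^{-20d}$, we obtain $\sum_z\E[g_zF_z]\le Ck\theta^7Z^{d/2}$. Comparing the two bounds gives $a_2(m,R)\le3\theta Z^d$.
\end{proof}

Let $\delta=K^{-\alpha^7}$, which is much smaller than $K^{-10\eta}$. For $1\le j\le6$, let $\ell_j$ be the least power of two that is at least $sK^{\alpha^{7-j}}$. As $\alpha$ is small, Lemma~\ref{lem:twoarm} gives
\[
a_2(s,\ell_1/2)\le\delta^{10},\qquad a_2(10\ell_j,\ell_{j+1}/2)\le\delta^{10}\quad(1\le j\le5).
\]
A cluster is \emph{long} if its diameter is at least $2\ell_1$. We write $X\lnk Y$ if some long cluster meets both $X$ and $Y$, which is an increasing event. Put $N^*_x=N_x(s,\ell_1/2)$ for $x\in\Z^d$. In an environment free on $\La_{\ell_1}(x)$, at most $N_x^*$ long clusters meet $B_x$. So in such an environment
\begin{equation}\label{eq:tri}
\PP(X\lnk Y)\ge\PP(X\lnk B_x)\,\PP(B_x\lnk Y)-\delta^{10}.
\end{equation}
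Two boxes are both connected to distance $\rho$ with probability at least $a^2$. Hence, for sites $x,y$,
\begin{equation}\label{eq:near}
\PP\big(B_x\lnk B_y\text{ in }\La_{\ell_{j+1}}(x)\big)\ge a^2-\delta^{10}\qquad\text{if }|x-y|\le9\ell_j,\ 1\le j\le5 .
\end{equation}
Finally $N^*_x\le N_x(s,3s)$, so (H2) gives
\begin{equation}\label{eq:mult}
\E(N_x^*-1)_+\le K^\eta\delta^{10}+K^{-\eta}\le2K^{-\eta}.
\end{equation}

The next result replaces the factor $K^{-\eta}$ in (H1) by $a^2$, at the price of a wider free region.

\begin{proposition}\label{prop:glue}
Let $A\subset\La_{K\rho/2}$ be a set of sites. Take an environment free on $A+\La_{2\ell_4}$, a compact set $X$ disjoint from $A+\La_{2\ell_4}$, and any compact set $T$. If $\PP(B_x\lnk T)\ge\kappa$ for all $x\in A$, then
\[
\PP(X\con T)\ge(a^2\kappa-6\delta)\,\PP(X\con B_A)-1/K .
\]
\end{proposition}

\begin{proof}
We may assume that $\kappa':=a^2\kappa-\delta>5\delta$. The \emph{level} of a point is its distance to $A$, and the level of a grain is that of its centre. By~\eqref{eq:tri} and~\eqref{eq:near}, $\PP(B_z\lnk T)\ge\kappa'$ for every site $z$ of level at most $\ell_3$.

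Let $M=\lceil\delta^{-10}\rceil$ and $t_k=4k\ell_2$ for $1\le k\le M$. Shell $k$ consists of the levels in $(t_k-2\ell_2,t_k+2\ell_2]$, all of which are below $\ell_3$. Let $\xi_k$ be the configuration of grains with level in $[t_k-5\ell_1,t_k-\ell_1]$.

For a site $z$ of level $t_k-3\ell_1$ with $N_z^*=1$, let $q_z$ be the first point of $\mathbb G$, in a fixed order, in the cluster counted by $N_z^*$. Call $z$ a \emph{relay} of shell $k$ if moreover
\[
\PP(q_z\con T\mid\xi_k)\ge\kappa'-\delta .
\]
Both $q_z$ and this property are determined by $\xi_k$. Shell $k$ is a \emph{success} if $X\con q_z$ for one of its relays $z$, using only frozen sets and grains of level above $t_k-2\ell_2$.

\emph{Step 1: there are many successes.} Let $\Sigma_k$ be the set of sites of level $t_k$. Their boxes cover all points of level $t_k$. So $X\con B_A$ implies the event $E_k$ that $X\con B_{\Sigma_k}$ using only frozen sets and grains of level above $t_k-\ell_1$.

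For each $x\in\Sigma_k$, fix a site $z$ of level $t_k-3\ell_1$ at distance $3\ell_1$ from $x$. Let $A_k$ be the set of those $x$ for which
\[
\PP(B_z\lnk T\mid\xi_k)\ge\kappa'-\delta,\qquad\PP\big(B_x\lnk B_z\text{ in }\La_{\ell_2}(x)\mid\xi_k\big)\ge a^2/4,\qquad N_z^*\le1 .
\]
The first two events are increasing, and their probabilities are at least $\delta$ and $a^2/4$. Hence $\PP(x\in A_k)\ge\delta a^2/4-\delta^{10}\ge\delta^2$. If $x\in A_k$, then $z$ is a relay and $\PP(B_x\con q_z\text{ in }\La_{\ell_2}(x)\mid\xi_k)\ge a^2/4$.

Let $\PP_k$ be the law given the grains of level above $t_k+2\ell_2$, and ignore the grains of level at most $t_k-2\ell_2$. On $E_k$ we can select a site of $\Sigma_k$ whose box is reached from $X$ without looking at $\xi_k$. Therefore $\PP_k(X\con B_{A_k})\ge\delta^2\,\PP_k(E_k)$. Now freeze $\xi_k$ as well, and apply (H1) to $A_k$, with the points $q_z$ of the relays as target. Averaging over $\xi_k$ gives
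\[
\PP_k(\text{shell $k$ is a success})\ge\tfrac14K^{-\eta}a^2\delta^2\,\PP_k(E_k)-1/K .
\]
So with $\PP_k$-probability at least $\delta^3$, either $E_k$ fails or shell $k$ is a success. Reveal the shells from the outside in, and compare with a $\mathrm{Bin}(M,\delta^3)$ variable. Outside an event of probability $1/(2K)$, the event $X\con B_A$ implies that there are at least $\delta^{-6}$ successes.

\emph{Step 2: sparse conditioning spoils few relays.} Let $S$ contain each $k\le M$ with probability $\delta^4$, independently of everything else. A relay $z$ of shell $k$ is \emph{spoiled} if
\[
\PP\big(q_z\con T\mid\xi_j,\ j\in S\cup\{k\}\big)<\kappa'-2\delta .
\]
Let $F_z$ be the probability of this over $S$, for fixed $\omega$.

Fix a value of $\xi_k$ for which $z$ is a relay. Take the Hoeffding decomposition of $\PP(q_z\con T\mid\xi_1,\dots,\xi_M)$ in the independent variables $\xi_j$, $j\ne k$. A non-constant term survives the conditioning on the variables in $S$ with probability at most $\delta^4$. By Chebyshev's inequality, $\E[F_z\mid\xi_k]\le\delta^2/4$.

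Finner's inequality~\cite{Fin} states that $\E\prod_If_I^{w_I}\le\prod_I(\E f_I)^{w_I}$ if each $f_I\ge0$ depends only on the independent variables indexed by $I$, and the weights $w_I\ge0$ satisfy $\sum_{I\ni j}w_I\le1$ for all $j$. Take $w_I=\delta^{-4}\PP(S\setminus\{k\}=I)$. Let $f_I=e$ if $I$ spoils $z$, and $f_I=1$ otherwise. We get
\[
\E\big[\exp(\delta^{-4}F_z)\mid\xi_k\big]\le\exp\big(2\delta^{-4}\,\E[F_z\mid\xi_k]\big)\le\exp(\delta^{-2}).
\]
Thus $F_z>\delta$ has probability at most $\exp(\delta^{-2}-\delta^{-3})$. There are at most $K^{3d}$ sites to consider. So outside an event of probability $1/(2K)$, every relay has $F_z\le\delta$.

\emph{Step 3: conclusion.} Fix $\omega\in\{X\con B_A\}$ outside the two exceptional events. Let $J$ be the set of successes, and for each $k\in J$ choose a relay $z_k$ with $X\con q_{z_k}$. We have $|J\cap S|\ge\delta^4|J|/2$ except with probability $4\delta^2$. The number of $k\in J\cap S$ with $z_k$ spoiled has mean at most $\delta^5|J|$. So it is less than $\delta^4|J|/2$ except with probability $2\delta$.

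Let $Q$ be the set of points $q_z$ of the unspoiled relays of the shells in $S$. We have shown that
\[
\PP(X\con Q)\ge(1-3\delta)\big(\PP(X\con B_A)-1/K\big).
\]
Given $S$ and $(\xi_j)_{j\in S}$, the set $Q$ is deterministic, and each of its points is connected to $T$ with probability at least $\kappa'-2\delta$. Theorem~\ref{thm:KN} now gives $\PP(X\con T)\ge(\kappa'-2\delta)\PP(X\con Q)$.
\end{proof}

\section{Bound on the correlation length}

We keep the setting of Section~\ref{sec:glue}, and begin by bounding the number of large clusters.

\begin{lemma}\label{lem:hit}
Let $R\ge4\ell_4$ be a power of two and let $\kappa\ge K^{-\eta}$. Let $R_1\le\rho/4$ be a multiple of $R$ with $R_1/R\ge(\log K)^2/(a^2\kappa)$. Let $T\subset\La_{2R_1+2R}$ be a set of sites such that $\PP(B_x\lnk B_T\text{ in }\La_R(x))\ge\kappa$ for every site $x\in\La_{2R_1}$ with a coordinate in $R\Z$. Then the mean number of clusters that are counted by $N(R_1,3R_1)$ and miss $B_T$ is at most $1/K$.
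\end{lemma}

\begin{proof}
Condition on the configuration in $\La_{3R_1+1}\setminus\La_{2R_1}$. Each counted cluster contains a cluster $X$ of this configuration that meets $\partial\La_{5R_1/2}$ and has diameter above $6s$. By~\eqref{eq:cover}, the mean number of such $X$ is at most $K^d$. Fix one of them.

For $1\le k\le R_1/(4R)$, let $t_k=2R_1-(4k-2)R$, and let $A_k$ be the set of sites on $\partial\La_{t_k}$. Reveal the shells $\La_{t_k+2R}\setminus\La_{t_k-2R}$ in turn, using only the grains revealed so far. If $X\con B_{A_k}$ has conditional probability at least $1/2$, then by Proposition~\ref{prop:glue}, $X\con B_T$ has conditional probability at least $a^2\kappa/4$. In either case, $X$ reaches $B_{A_k}$ but not $B_T$ with conditional probability at most $1-a^2\kappa/4$. So the cluster of $X$ meets $\La_{R_1}$ and misses $B_T$ with probability at most $\exp(-c(\log K)^2)$.
\end{proof}

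For a site $x$, let $W_x(R)$ be the number of sites $y$ with $y_1=x_1$ and $B_x\lnk B_y$ in $\La_R(x)$.

\begin{lemma}\label{lem:count}
Let $R,\kappa,R_1$ be as in Lemma~\ref{lem:hit}, and suppose that $\PP(W_0(R)\ge M)\ge2\kappa$ for some $M\ge1$.
\begin{enumerate}
\item[(a)] Let $R\le R'\le\rho$ and $k\in2s\Z$. The hyperplane $\{y_i=k\}$ contains a set $T\subset\La_{R'+2R}$ of at most $C(R'/s)^{d-1}(\log K)^2/M$ sites, such that $\PP(B_x\lnk B_T\text{ in }\La_R(x))\ge\kappa$ for all sites $x\in\La_{R'}$ of the hyperplane.
\item[(b)] With $t=C(R_1/R)(R_1/s)^{d-1}(\log K)^2/M$, we have $\E(N(R_1,3R_1)-t)_+\le3tK^{-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), put each site of the hyperplane in $\La_{R'+2R}$ into $T$ independently, with probability $\min(1,(\log K)^2/M)$. A given set of at least $M$ sites is missed with probability at most $\exp(-(\log K)^2)$. By Markov's inequality and a union bound over $x$, some realisation of $T$ has the required properties.

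For (b), let $T$ be the union of these sets over all $i$ and all $k\in R\Z$ with $|k|\le2R_1$, taking $R'=2R_1$. Then $1\le|T|\le t$. At most $\sum_{y\in T}N_y^*$ of the counted clusters meet $B_T$. Now use~\eqref{eq:mult} and Lemma~\ref{lem:hit}.
\end{proof}

The next proposition is the central step. It finds a scale at which a cluster nearly fills a hyperplane.

\begin{proposition}\label{prop:fat}
There is a power of two $R_2\in[4\ell_4,K^{2\alpha}s]$ such that
\[
\PP\big(W_0(R_2)\ge K^{-6d\gamma}(R_2/s)^{d-1}\big)\ge2K^{-\gamma}.
\]
\end{proposition}

\begin{proof}
Let $\kappa=K^{-3\nu}$ and $v=\ell_5e_1$. Let $\Delta\in[K^\gamma,2K^\gamma)$ and $\Theta\in[K^{7\nu},2K^{7\nu})$ be powers of two.

\emph{Step 1: choice of scales.} Let $E(R)=\{B_0\lnk B_v\text{ in }\La_R\}$. This event is empty for $R=\ell_5/2$. By~\eqref{eq:near}, it has probability at least $a^2/2$ for $R\ge\ell_6$. At most $1/\gamma$ multiplications by $\Delta$ lead from the first scale to beyond the second. So there is a power of two $R^-\in[\ell_5/2,\ell_6]$ such that, with $R^+=\Delta R^-$,
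\begin{equation}\label{eq:merge}
\PP\big(E(R^+)\setminus E(R^-)\big)\ge\gamma a^2/2\ge6\kappa .
\end{equation}

For $4\ell_4\le R\le R^-$, let $M(R)$ be the largest integer with $\PP(W_0(R)\ge M(R))\ge2\kappa$. It is non-decreasing in $R$ and lies in $[1,K^d]$. So some $R=\Theta^{-j}R^-$ with $0\le j\le\lceil d/\gamma\rceil$ satisfies $M(R)\le K^\gamma M(R/\Theta)$. As $\nu$ is small, all the scales involved are at least $K^{-\gamma}R^-\ge4\ell_4$. Fix this $R$ and write $M=M(R)$. Let $R_1$ be the largest power of two below $R/(1000d)$. Lemma~\ref{lem:count}(b), applied at the scale $R/\Theta$, gives
\begin{equation}\label{eq:few}
\E N(R_1,3R_1)\le K^{2\gamma}(R/s)^{d-1}/M .
\end{equation}

\emph{Step 2: pieces.} Partition $V=[-4R^+,4R^+)^d$ into cubic \emph{tiles} of side $R$, and put $\Pi=(R^+/s)^d$. A \emph{piece} is a cluster in a tile that meets both $\La_{R_1}(y)$ and $\partial\La_{3R_1}(y)$, for some $y\in R_1\Z^d$ with $\La_{3R_1+1}(y)$ inside that tile. By~\eqref{eq:few},
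\begin{equation}\label{eq:pieces}
\E\,\#\{\text{pieces}\}\le CK^{2\gamma}\,\Pi\,s/(RM).
\end{equation}
A site is \emph{deep} if it is at distance at least $4R_1$ from the boundary of its tile. For a piece $\cC$, take the deep sites $x$ of its tile for which $B_x$ meets $\cC$. Remove those in any hyperplane $\{x_1=k\}$ that contains more than $M$ of them, and call the remaining set $S(\cC)$. Pieces are long, so~\eqref{eq:mult} gives $\E\sum_\cC|S(\cC)|\le C\Pi$.

Call a site $x\in\La_{R^+}$ \emph{marked} if
\begin{itemize}
\item $x$ and $x+v$ are deep,
\item the translate by $x$ of the event in~\eqref{eq:merge} occurs, and
\item $W_x(R)\le M$ and $W_{x+v}(R)\le M$.
\end{itemize}
The first condition holds for at least half of the sites. The other two hold together with probability at least $2\kappa$. So the mean number of marked sites is at least $c\kappa\Pi$.

Let $x$ be marked. A long cluster in $\La_{R^+}(x)$ meeting $B_x$ and $B_{x+v}$ has a grain centred outside $\La_{R^-}(x)$, so its diameter exceeds $6R_1$. It therefore contains a piece $\cC_x$ of the tile of $x$ that meets $B_x$, and a piece $\cC_x'$ of the tile of $x+v$ that meets $B_{x+v}$. The tile of any site $y$ lies in $\La_R(y)$. This shows that $x\in S(\cC_x)$, that $x+v\in S(\cC'_x)$, and that $\cC_x\ne\cC'_x$.

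\emph{Step 3: pieces are followed by disjoint connected sets.} For a piece $\cC$ and a configuration $\omega'$ in $V$, put
\[
f_\pm(\cC,\omega')=\max_{\mathcal D\text{ a long cluster of }\omega'}\#\{x\in S(\cC):B_{x\pm v}\text{ meets }\mathcal D\},
\]
with $\max\emptyset=0$. These functions are increasing in $\omega'$.

Partition $\omega_V$ into the pieces and the remaining single grains. Merge two intersecting classes at a time, until the classes are the clusters in $V$. The \emph{weight} of a class is the number of pieces of the form $\cC_x$ or $\cC'_x$ in it. For each marked $x$, there is a merge that unites the classes of $\cC_x$ and $\cC'_x$. Charge $x$ to whichever of these two pieces is in the lighter class, breaking ties arbitrarily.

When a piece $\cC$ is charged, the weight of its class at least doubles. So $\cC$ is charged at no more than $C\log K$ merges. At each of them the other class is connected, is long, and has no grain in common with $\cC$. Hence
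\[
\#\{\text{marked sites}\}\le C\log K\sum_\cC\sum_\pm f_\pm(\cC,\omega_V\setminus\cC).
\]
By the multivariate Mecke formula, given that $\cC$ is a cluster in its tile, $\omega_V\setminus\cC$ is a Poisson process from which the grains of the tile that meet $\cC$ have been deleted. So when taking expectations we may replace $\omega_V\setminus\cC$ by an independent copy $\omega'$ of $\omega_V$.

For a site $w$, let $\tau(w)=\PP(B_0\lnk B_w\text{ in }\La_{16R^+})$, and let $I=\{w_1:\tau(w)\ge\kappa^3\}$. For fixed $\cC$,
\[
\big(\E f_\pm(\cC,\omega')\big)^2\le\E f_\pm(\cC,\omega')^2\le\sum_{x,z\in S(\cC)}\tau(z-x)\le\kappa^3|S(\cC)|^2+M|I||S(\cC)| .
\]
Take square roots, sum over the pieces, and use Cauchy--Schwarz with~\eqref{eq:pieces}. The factor $M$ cancels, and we obtain
\[
\frac{c\kappa\Pi}{\log K}\le C\kappa^{3/2}\Pi+C\Pi\big(K^{2\gamma}|I|s/R\big)^{1/2}.
\]
Since $R^+\le2K^{2\gamma}R$, it follows that $|I|\ge K^{-5\gamma}R^+/s$.

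\emph{Step 4: reflection.} If $\tau(w)\ge\kappa^3$, then $|w|\le17R^+$. By reflection, $B_w\lnk B_{2w_1e_1}$ in $\La_{16R^+}(2w_1e_1)$ with probability at least $\kappa^3$. Make one such double step in each of the directions $e_2,\dots,e_d$, and apply~\eqref{eq:tri}. With $R_2=64R^+$, this gives
\[
\PP(B_0\lnk B_y\text{ in }\La_{R_2})\ge\kappa^{6d}-2d\delta^{10}\ge4K^{-\gamma}\qquad\text{for all }y\in\{0\}\times(2I)^{d-1}.
\]
So with probability at least $2K^{-\gamma}$, at least a fraction $2K^{-\gamma}$ of these $|I|^{d-1}$ sites is counted by $W_0(R_2)$.
\end{proof}

\begin{proposition}\label{prop:step}
$\mathrm H(K)$ implies $\mathrm H(K')$ for some power of two $K'\in[K^{1/2},K^{1-\alpha^3}]$.
\end{proposition}

\begin{proof}
With $R_2$ and $\Delta$ as above, let $s'=\Delta^2R_2$ and $K'=\rho/s'$. Then $K'$ is in the stated range. Apply Lemma~\ref{lem:count}(b) with $R=R_2$, $R_1=s'$ and $\kappa=K^{-\gamma}$. It gives $\E(N(s',3s')-t)_+\le3tK^{-\eta}$ with $t\le K^{C\gamma}$. As $\gamma$ is small compared with $\alpha^3\eta$, this implies (H2) for $K'$.

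In the rest of the proof, sites and boxes $B_x$ still refer to the scale $s$. We claim that
\begin{equation}\label{eq:two}
\PP(B_x\lnk B_y\text{ in }\La_{20s'})\ge K^{-C\gamma}\qquad\text{for all sites }x,y\in\La_{s'} .
\end{equation}
Let $k\in2s\Z\cap[s'/2,2s']$, and let $A$ be the set of sites on the face $\{y_1=k\}$ of $\La_k$. Then $\PP(B_0\con B_A\text{ in }\La_{2k})\ge a/2d$. Let $T$ be given by Lemma~\ref{lem:count}(a) with $R'=k$, so that $|T|\le K^{C\gamma}$. Proposition~\ref{prop:glue} gives $\PP(B_0\con B_T\text{ in }\La_{2k})\ge K^{-2\gamma}$. Hence some site $y$ with $y_1=k$ has $\PP(B_0\lnk B_y\text{ in }\La_{2k})\ge K^{-C\gamma}$. By reflection and~\eqref{eq:tri},
\[
\PP(B_0\lnk B_{2ke_1}\text{ in }\La_{4k})\ge K^{-C\gamma}.
\]
From any site of $\La_{s'}$, one such step in each direction leads to within $2s$ of $(3s',\dots,3s')$. Now~\eqref{eq:two} follows from~\eqref{eq:tri} and~\eqref{eq:near}.

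Let $A'$, $X$, $T$, $\kappa$ and the environment be as in (H1) for $K'$. In particular $\kappa\ge K^{-3\eta}$. Let $x\in A'$, and let $y$ be a site in $\La_{s'}(x)$. Apply Proposition~\ref{prop:glue} to the set of all sites of $\La_{s'}(x)$, with $T$ as the source and $B_y$ as the target. By~\eqref{eq:two}, we get $\PP(T\con B_y)\ge K^{-C\gamma}\kappa$. Any cluster realising this connection is long.

We can therefore apply Proposition~\ref{prop:glue} again, to the set of all these $y$, with source $X$ and target $T$. This gives
\[
\PP(X\con T)\ge K^{-C\gamma}\kappa\,\PP(X\con A'+\La_{s'})-1/K .
\]
As $K^{-C\gamma}\ge K^{-\eta/2}\ge(K')^{-\eta}$, this is (H1) for $K'$.
\end{proof}

\begin{proposition}\label{prop:end}
If $\rho\ge K_1$ is flat, then $L(\lambda)\le\rho$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:base} and Proposition~\ref{prop:step}, $\mathrm H(K)$ holds for some $K\in[K_1,K_1^2]$. For this $K$, \eqref{eq:eps} gives $1-a\le K^{-d2^d}$. The coordinate hyperplanes cut the faces of $\La_t$ into $d2^d$ congruent parts. For $s<t\le\rho$, symmetry and Harris's inequality show that $B_0$ is joined in $\La_{t+1}$ to any given part with probability at least $1-1/K$.

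Let $R=\ell_6$. We claim that
\begin{equation}\label{eq:steer}
\PP(B_x\lnk B_0\text{ in }\La_{3R})\ge1-C\delta\log K\qquad\text{for all sites }x\in\La_R .
\end{equation}
By~\eqref{eq:near}, this probability is at least $1-\delta$ for $x\in\La_{\ell_5}$. Suppose it is at least $1-u$ on the sites of $\prod_i[-t_i,t_i]$, where $t\in[\ell_5,R/2]$ is a power of two, all $t_i\in\{t,2t\}$, and $t_j=t$. Let $x$ be a site that is added when $t_j$ is doubled. One of the $d2^d$ parts of $\partial\La_t(x)$ lies in the old rectangle. Apply Proposition~\ref{prop:glue} to the sites of that part, with $X=B_x$ and $T=B_0$. It shows that the probability at $x$ is at least $1-u-10\delta$. At most $d\log_2K$ doublings are needed, which proves~\eqref{eq:steer}.

Let $R_1=4R\lceil\log K\rceil^3$ and $T=R\Z^d\cap\La_{2R_1}$. By~\eqref{eq:steer}, Lemma~\ref{lem:hit} applies with $4R$ in place of $R$ and $\kappa=1/2$. So with probability at least $1-\delta(\log K)^C>1-u_0$, all of the following hold:
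\begin{itemize}
\item $N_y^*\le1$ for all $y\in R\Z^d\cap\La_{5R_1}$;
\item $B_y\lnk B_{y'}$ in $\La_{3R}(y)$ for all neighbours $y,y'$ in this grid;
\item every cluster counted by $N(R_1,3R_1)$ meets $B_T$.
\end{itemize}
On this event the origin is $R_1$-good. Hence $L(\lambda)\le R_1\le\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $j_0=\lceil\log_2K_1\rceil$, and let $J\ge j_0$ satisfy $2^J<L(\lambda)$. By Proposition~\ref{prop:end}, no $2^j$ with $j_0\le j\le J$ is flat. Start from $j=J$, and choose $1\le k\le j$ with $a_1(2^{j-k},2^j)<2^{-\eps k}$. Replace $j$ by $j-k-1$, and repeat until $j<j_0$.

The chosen values of $k$ add up to at least $(J-j_0)/2$. The crossings of the chosen annuli depend on disjoint sets of grains. So $a_1(1,2^J)\le2^{-\eps(J-j_0)/2}$, and the proposition follows by monotonicity in $t$.
\end{proof}

\section{Asymptotics of the mixing and relaxation time}\label{sec:mix}

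Rescale $G$ so that its vertices are the centres of unit balls. The intensity is then $\lambda=(r/2)^d$, the torus has side $H=2n^{1/d}/r$, and $\lambda-\lambda_c\asymp r-r_g$. Let $\beta=\beta(d)>0$ be a small constant, chosen last, and assume that $\lambda-\lambda_c\ge H^{-\beta}$. We write $f\preceq g$ if $f\le H^{C\beta}g$ for all large $n$, with $C$ independent of $\beta$.

Let $R=100^kL(\lambda)$, where $k$ is least with $2^k\ge H^\beta$. By Theorem~\ref{thm:L}, $R\preceq1$. Divide the torus dyadically into \emph{cells} with side in $(R/4,R/2]$. Let $\cG$ be the event that every cell has an $R$-good centre and contains at most $R^{d+1}$ vertices. By Lemma~\ref{lem:ren}, $\PP(\cG^c)\le\exp(-H^\beta/2)$.

On $\cG$, all crossing clusters lie in one component $\Gamma$. A vertex belongs to $\Gamma$ exactly when its ball is connected to distance $4R$ from it, so $\Gamma=L_1(G)$. The \emph{anchor} of a cell is the vertex of its crossing cluster that is nearest to its centre. Vertices of $\Gamma$ at distance $O(R)$ are joined by a path that stays within distance $O(R)$, and such a path has $\preceq1$ edges.

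For functions on $\Gamma$, and for antisymmetric functions on its edges, put
\[
\ip f{f'}=H^{-d}\sum_x\deg(x)f(x)f'(x),\qquad\ip g{g'}=H^{-d}\sum_eg(e)g'(e),
\]
and $\|f\|^2=\ip f{\bar f}$. On $\cG$ we have $1\preceq\ip11\preceq1$. Let $\nabla f(x,y)=f(y)-f(x)$, with adjoint $\nabla^*$, so that $P=I-\frac12\nabla^*\nabla$. Let $\dx_i(x,y)$ be the $i$th coordinate of the displacement from $x$ to $y$. For a cube $B$ made of cells, let $f_B$ be the average of $f$ over the anchors of these cells.

\begin{lemma}\label{lem:crude}
The following hold on $\cG$.
\begin{enumerate}
\item[(a)] For the partition of the torus into dyadic cubes $B$ of side $M\ge R$,
\[
H^{-d}\sum_B\sum_{x:\,\mathrm{dist}(x,B)\le2}\deg(x)|f(x)-f_B|^2\preceq M^2\|\nabla f\|^2 .
\]
\item[(b)] $\trel\preceq H^2$, and $\|P^tf\|_\infty\preceq(H^2/t)^{d/4}\|f\|$ for $1\le t\le H^2$.
\item[(c)] $\|\sum_{j<t}P^j\nabla^*g\|_\infty\preceq\sqrt t\,\|g\|_\infty$ for all $t\ge1$. The equation $\nabla^*\nabla v=\nabla^*g$ has a solution with $\|v\|_\infty\preceq H\|g\|_\infty$.
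\end{enumerate}
\end{lemma}

\begin{proof}
Join each vertex to the anchor of its cell, and the anchors of neighbouring cells to each other, by paths as above. Their lengths and their congestion are $\preceq1$. So the Poincar\'e inequality of a lattice cube and the Nash inequality of a lattice torus transfer to $\Gamma$, with a loss $\preceq1$. The first gives (a), and the bound on $\trel$ when $M=H$. The second gives the bound on $P^t$; see~\cite{DS}.

For (c) we use an entropy argument as in~\cite{BDKY}. Fix $x$, and let $p_j=P^j(x,\cdot)/\pi$. Let $\Phi(u)=u\log u$ and $S_j=\sum_y\pi(y)\Phi(p_j(y))\in[0,C\log H]$. The value $p_{j+1}(y)$ is the average of $(p_j(y)+p_j(z))/2$ over the neighbours $z$ of $y$. Moreover
\[
\frac{\Phi(u)+\Phi(u')}2-\Phi\Big(\frac{u+u'}2\Big)\ge\frac{(u-u')^2}{4(u+u')}.
\]
By Jensen and Cauchy--Schwarz, the average of $|\nabla p_j|$ over the edges is at most $(8(S_j-S_{j+1}))^{1/2}$. Since $P^j\nabla^*g(x)=\ip g{\nabla p_j}/\ip11$, summing over $j<t$ gives the first claim. For the second, take $v=\frac12\sum_{j\ge0}P^j\nabla^*g$. The terms with $j\ge\trel(\log H)^2$ are negligible.
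\end{proof}

The \emph{corrector} $\varphi_i$ is the function with $\ip{\varphi_i}1=0$ that minimises the norm of $h_i=\dx_i+\nabla\varphi_i$. Thus $\nabla^*h_i=0$, and $\|h_i\|$ and $\|\nabla\varphi_i\|$ are at most $\|\dx_i\|\preceq1$. Define
\[
D=\frac{\E[\|h_1\|^2;\cG]}{\E[\ip11;\cG]},\qquad D_n=\frac{r^2D}4,
\]
so that $H^2/D=n^{2/d}/D_n$.

\begin{lemma}\label{lem:D}
For large $n$, $c(\lambda-\lambda_c)^C\le D\le C(\lambda-\lambda_c)^c$.
\end{lemma}

\begin{proof}
Take a grid on the torus with spacing in $[L/4,L/2]$. It has $\asymp(H/L)^{d-2}$ layers parallel to $e_1$ and $e_2$. Cut each layer open in the direction $e_2$ to form a cylinder. As $u_0$ is small, a Peierls argument shows that with high probability, at least half of the points on every $*$-path between the two ends of a given cylinder are $L$-good. By planar duality, that cylinder then has $cH/L$ disjoint winding circuits of $L$-good points.

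By Lemma~\ref{lem:ren}, on $\cG$ each circuit yields a closed walk in $\Gamma$ along which $h_1$ sums to $H$. These walks together use each edge $O(1)$ times. Therefore
\[
cH(H/L)^{d-1}\le\E\Big[\sum_e|h_1(e)|;\cG\Big]\le H^d\sqrt D\;\E[\ip11;\cG]\le CH^d\sqrt D,
\]
and the lower bound follows from Theorem~\ref{thm:L}.

Since $h_1$ is divergence free, an edge with $h_1\ne0$ lies on a simple cycle along which $h_1>0$. Such a cycle must wind around the torus. Let $\theta$ be the probability that the unit ball at the origin is connected to $\partial\La_{H/5}$. By the Mecke formula and the BK inequality~\cite{MR}, the mean number of edges on winding simple cycles is at most $CH^d\theta^2$. Also $\|h_1\|^2=\ip{h_1}{\dx_1}$ implies that $\|h_1\|\le\|\dx_1\mathbf 1_{h_1\ne0}\|$. Hence $\E[\|h_1\|^2;\cG]\le C\theta^2$.

On the other hand $\E[\ip11;\cG]\ge c\theta$, because $\theta\ge cH^{-\beta}$ is much larger than the contribution of $\cG^c$. So $D\le C\theta$. Now apply~\eqref{eq:holder} with $t=2+(\lambda-\lambda_c)^{-1/(2d)}$.
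\end{proof}

An edge function $g$, defined for $\omega\in\cG$, is \emph{local} if $|g|\preceq1$ and its value on an edge depends only on the vertices within distance $O(R)$ of that edge.

\begin{lemma}\label{lem:var}
If $g$ is local, then $\operatorname{Var}(\mathbf 1_\cG\ip g{\nabla\varphi_i})\preceq H^{2-d}$. The same bound holds for $\mathbf 1_\cG\ip g{\dx_i}$, and for $\mathbf 1_\cG\ip{\mathbf 1_B}1$ with $B$ any cube.
\end{lemma}

\begin{proof}
We use the Efron--Stein inequality over the cells, and drop the index $i$. Resample one cell, and mark the new objects with a prime. All three variables are $\preceq1$, so we may assume that both configurations lie in $\cG$. Then $(\Gamma,g)$ and $(\Gamma',g')$ agree outside a cube $U$ of side $O(R)$ around the cell. The last two variables change by $\preceq H^{-d}$, which settles their case.

For the first, let $v'$ solve $\nabla^*\nabla v'=\nabla^*g'$ on $\Gamma'$ with $\|v'\|_\infty\preceq H$. Define $\tilde v$ on $\Gamma$ to equal $v'$ outside $U$ and $0$ inside. Define $\tilde\varphi$ on $\Gamma'$ to equal $\varphi$ outside $U$, and the value of $\varphi$ at the old anchor of the cell inside $U$. Then
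\[
\ip g{\nabla\varphi}\approx\ip{g'}{\nabla\tilde\varphi}'=\ip{\nabla v'}{\nabla\tilde\varphi}'\approx\ip{\nabla\tilde v}{\nabla\varphi}=-\ip{\nabla\tilde v}{\dx}\approx-\ip{\nabla v'}{\dx}'=\ip{g'}{\nabla\varphi'}' .
\]
The equalities come from the equations for $v'$, $\varphi$ and $\varphi'$. The two sides of each $\approx$ differ only through edges near $U$. So each error is $\preceq H^{1-d}(1+\sum_e|\nabla\varphi(e)|)$, where $e$ runs over the edges of $\Gamma$ within distance $O(R)$ of the cell. Squaring and summing over the cells gives $\preceq H^{2-d}(1+\|\nabla\varphi\|^2)\preceq H^{2-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
The bounds on $D_n$ are Lemma~\ref{lem:D}. Let $\chi=1/(10d)$, and partition the torus into dyadic cubes $B$ of side $M\asymp H^{1-\chi}$. An edge belongs to the cube containing its midpoint.

\emph{Step 1: averages over cubes.} Put $m_B=\ip{\mathbf 1_B}1$ and $J_B^{ij}=\ip{\mathbf 1_B\,\dx_j}{h_i}$. By translation invariance and cubic symmetry, $\E[J_B^{ij};\cG]=D\,\mathbf 1_{i=j}\,\E[m_B;\cG]$.

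For adjacent cubes $B,B'$, join each anchor of $B$ to the corresponding anchor of $B'$ through the anchors in between, using paths chosen by a local rule. This writes $(\varphi_i)_{B'}-(\varphi_i)_B$ as $M(H/M)^d\ip g{\nabla\varphi_i}$ with $g$ local. Its expectation on $\cG$ is zero, by translation invariance.

There are $O(H^{1/10})$ variables here, and $d\ge3$. By Lemma~\ref{lem:var} and Chebyshev's inequality, with high probability all of the $m_B$, $J_B^{ij}$ and $\ip g{\nabla\varphi_i}$ are within $H^{-1/3}$ of their means. We work on this event and on $\cG$. Since $(H/M)^dH^{-1/3}\le H^{-\chi}$, any two of the averages $(\varphi_i)_B$ differ by $\preceq M$. Together with Lemma~\ref{lem:crude}(a), we obtain
\begin{equation}\label{eq:avg}
\|\varphi_i\|\preceq M,\qquad|J_B^{ij}-D\mathbf 1_{i=j}m_B|\preceq H^{-\chi}(M/H)^d,\qquad\pi(B)=(1+o(1))(M/H)^d .
\end{equation}

\emph{Step 2: approximate eigenfunctions.} In this step $|\cdot|$ is the Euclidean norm. For $k\in\Z^d\setminus\{0\}$, let $\zeta=2\pi k/H$, $\psi(x)=e^{\mathrm i\zeta\cdot x}$ and $\mu=D|\zeta|^2/2$. We claim that for $t\preceq H^2$,
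\begin{equation}\label{eq:four}
\|P^t\psi-e^{-\mu t}\psi\|_\infty\preceq|k|^3H^{-\chi/d}.
\end{equation}
We may assume that $|k|\le H^\chi$. Let $w=\psi\,(1+\mathrm i\zeta\cdot\varphi)$, and write $\hat f$ for the average of $f$ over the two ends of an edge. Then $\nabla(ff')=\hat f\nabla f'+\hat f'\nabla f$, and $\nabla\psi=\mathrm i\hat\psi\,\zeta\cdot\dx+O(|\zeta|^2)$. So by~\eqref{eq:avg},
\[
\|w-\psi\|\preceq|\zeta|M,\qquad\|\nabla w-\mathrm i\hat\psi\,\zeta\cdot h\|\preceq|\zeta|^2M .
\]
For any $f$ we have $\ip{\zeta\cdot h}{\nabla(\psi f)}=0$, and therefore
\[
\ip{\mathrm i\hat\psi\,\zeta\cdot h}{\nabla f}=-\mathrm i\ip{\zeta\cdot h}{\hat f\,\nabla\psi}=\ip{\zeta\cdot h}{\hat f\hat\psi\,\zeta\cdot\dx}+O(|\zeta|^3\|h\|\|f\|).
\]
On each cube $B$, replace $\hat f\hat\psi$ by $(f\psi)_B$. By Lemma~\ref{lem:crude}(a), the error is $\preceq|\zeta|^2M(\|\nabla f\|+|\zeta|\|f\|)$. The main term becomes $\sum_B(f\psi)_B\sum_{i,j}\zeta_i\zeta_jJ_B^{ij}$. By~\eqref{eq:avg}, it equals $2\mu\sum_B(f\psi)_Bm_B$ up to an error $\preceq|\zeta|^2H^{-\chi}\|f\|$. We use Lemma~\ref{lem:crude}(a) once more to return to $2\mu\ip\psi f$, and then replace $\psi$ by $w$. Altogether, $b=(I-P-\mu)w$ satisfies
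\[
|\ip bf|\preceq|k|^3H^{-2-\chi}\big(\|f\|+H\|\nabla f\|\big)\qquad\text{for all }f .
\]
The walk is lazy, so $\|\nabla P^jf\|\le C(j+1)^{-1/2}\|f\|$. By duality, $\|P^jb\|\preceq|k|^3H^{-2-\chi}(1+H/\sqrt{j+1})$. Since
\[
P^tw-(1-\mu)^tw=-\sum_{j<t}(1-\mu)^{t-1-j}P^jb,
\]
we get $\|P^t\psi-e^{-\mu t}\psi\|\preceq|k|^3H^{-\chi}$. To pass to the supremum norm, let $t_0=\lceil H^{2-2\chi/d}\rceil$ and write
\[
P^t\psi-e^{-\mu t}\psi=P^{t_0}(P^t\psi-e^{-\mu t}\psi)+(P^t-e^{-\mu t})(\psi-P^{t_0}\psi).
\]
The first term is $\preceq|k|^3H^{-\chi/2}$ by Lemma~\ref{lem:crude}(b). The second is $\preceq|k|H^{-\chi/d}$ by Lemma~\ref{lem:crude}(c) with $g=\nabla\psi$. This proves~\eqref{eq:four}.

\emph{Step 3: total variation.} Fix $\tau>0$, and let $t=\lfloor\tau H^2/D\rfloor$. Then $H^2\preceq t\preceq H^2$ by Lemma~\ref{lem:D}. Let $q_\tau$ be the heat kernel of Brownian motion on $\R^d/\Z^d$.

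Partition the torus into dyadic cubes $B'$ of side $\asymp H^{1-\chi'}$, where $\chi'$ is small in terms of $\chi$, and $\beta$ is small in terms of $\chi'$. Each $\mathbf 1_{B'}$ lies between two smooth functions that differ only within distance $H^{1-2\chi'}$ of $\partial B'$, and whose Fourier coefficients $c_k$ satisfy $\sum_k|k|^3|c_k|\le H^{C\chi'}$. So~\eqref{eq:four} gives, uniformly in $x\in\Gamma$,
\[
\sum_{B'}\Big|P^t(x,B')-H^{-d}\int_{B'}q_\tau\big((y-x)/H\big)\,\mathrm dy\Big|\to0 .
\]
By Lemma~\ref{lem:crude}(b), the density $p_t(x,\cdot)=P^t(x,\cdot)/\pi$ satisfies $\|\nabla p_t(x,\cdot)\|\preceq1/H$. By Lemma~\ref{lem:crude}(a), its distance in $L^1(\pi)$ from a function that is constant on each $B'$ is $\preceq H^{-\chi'}$. Using the last part of~\eqref{eq:avg}, we conclude that
\begin{equation}\label{eq:llt}
\max_x\sum_y\pi(y)\big|p_t(x,y)-q_\tau\big((y-x)/H\big)\big|\to0 .
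\end{equation}
Hence $\max_xd_{\rm TV}(P^t(x,\cdot),\pi)\to\frac12\int|q_\tau-1|$. The limit is continuous and strictly decreasing in $\tau$, which proves the statement about $\tmix(\vartheta)$.

\emph{Step 4: the spectral gap.} On $L^2(\pi)$, the kernel $p_t-1$ has operator norm $(1-1/\trel)^t$. By~\eqref{eq:avg}, the Fourier modes are asymptotically orthonormal in $L^2(\pi)$. So the norm of the kernel $q_\tau((y-x)/H)-1$ tends to $e^{-2\pi^2\tau}$. Both kernels are symmetric, and by~\eqref{eq:llt} and the Schur test their difference has norm $o(1)$. Therefore $t/\trel\to2\pi^2\tau$.
\end{proof}

\appendix

\section{Proofs of Lemma~\ref{lem:ren} and Corollary~\ref{cor:xi}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:ren}]
A chain from $\La_{R/4}(x)$ to $\partial\La_{4R}(x)$ starts in the crossing clusters of both $x$ and $y$. This is the first claim.

Let $u(R)$ be the probability that the origin is not $R$-good, for $R$ even. Consider the points of $(R/2)\Z^d\cap\La_{500R}$. Points at distance more than $10R$ are good independently. So except with probability $C_1u(R)^2$, where $C_1=C_1(d)\ge1$, all points that are not $R$-good lie in one cube of side $10R$. The grid points outside this cube form a connected set, both in $\La_{500R}$ and in $\La_{200R}$. The first fact gives $\La_{25R}\con\partial\La_{400R}$. Every cluster counted by $N(100R,300R)$ contains the crossing cluster of a grid point in $\La_{200R}$ outside the cube, so the second fact gives $N(100R,300R)=1$. Thus $u(100R)\le C_1u(R)^2$, and the second claim holds if $u_0\le1/(eC_1)$.

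If $u_0$ is small, a Peierls argument shows that the $L$-good points of $(L/2)\Z^2\times\{0\}^{d-2}$ percolate. This gives an unbounded cluster in the slab. Finally $u(R)$ is continuous in $\lambda$, so $L(\lambda_c)<\infty$ would imply percolation at some $\lambda<\lambda_c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xi}]
For (a) we may assume that $t\ge10L$. Suppose that the cluster $\cC$ of the origin is bounded and meets $\partial\La_t$. The points $z\in(L/2)\Z^d$ for which $\cC$ meets $\La_{L/4}(z)$ form a finite $*$-connected set. Its exterior $*$-boundary is connected~\cite{Tim}, surrounds the origin, and has at least $ct/L$ points. None of them is $L$-good. Indeed, if such a point $z$ were good, then $\cC$ would contain its crossing cluster, which meets $\La_{L/4}(z)$. A Peierls argument bounds the probability by $Ce^{-ct/L}$, and we apply Theorem~\ref{thm:L}.

Part (b) follows from Theorem~\ref{thm:L} and Lemma~\ref{lem:ren}.

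For (c), let $g_p(m)$ be the probability that the origin is connected to graph distance $m$. Menshikov's inequality~\cite[Section~5.2]{Gri} states that
\[
g_p(m)\le g_{p_c}(m)\exp\Big(-(p_c-p)\Big[\frac m{\sum_{i\le m}g_{p_c}(i)}-1\Big]\Big).
\]
With~\eqref{eq:holder} at $\lambda_c$, this gives $g_p(m)\le C\exp(-c(p_c-p)m^c)$. So for some $m\le C(p_c-p)^{-C}$, the mean number of vertices at graph distance $m$ that are connected to the origin is at most $1/2$. The BK inequality then gives $g_p(km)\le2^{-k}$ for all $k$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AB} M. Aizenman and D. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.
\bibitem{AKN} M. Aizenman, H. Kesten and C. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} 111, 1987.
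\bibitem{AD} S. Armstrong and P. Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.} 71, 2018.
\bibitem{AK} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.}, 2025.
\bibitem{AV} S. Armstrong and R. Venkatraman. Quantitative homogenization and large-scale regularity of Poisson point clouds. Preprint, 2023.
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43, 2015.
\bibitem{BR} A. Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.
\bibitem{Cerf} R. Cerf. A lower bound on the two-arms exponent for critical percolation on the lattice. \emph{Ann. Probab.} 43, 2015.
\bibitem{DS} P. Diaconis and L. Saloff-Coste. Nash inequalities for finite Markov chains. \emph{J. Theoret. Probab.} 9, 1996.
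\bibitem{DLP} J. Ding, E. Lubetzky and Y. Peres. Mixing time of near-critical random graphs. \emph{Ann. Probab.} 40, 2012.
\bibitem{DKT} H. Duminil-Copin, G. Kozma and V. Tassion. Upper bounds on the percolation correlation length. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Subcritical phase of $d$-dimensional Poisson--Boolean percolation and its vacant set. \emph{Ann. H. Lebesgue} 3, 2020.
\bibitem{Fin} H. Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20, 1992.
\bibitem{GO} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem{Gou} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.
\bibitem{Gri} G. Grimmett. \emph{Percolation}. Second edition, Springer, 1999.
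\bibitem{GM} G. Grimmett and J. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London A} 430, 1990.
\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.
\bibitem{HS} M. H. Haaland and A. \v Sarkovi\'c. Mixing time of the random walk on the giant component of the random geometric graph. arXiv preprint, 2025.
\bibitem{KMM} M. Kiwi, C. Martinez and D. Mitsche. Mixing time and isoperimetry in random geometric graphs. arXiv:2510.19951.
\bibitem{KN} G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.
\bibitem{MR} R. Meester and R. Roy. \emph{Continuum Percolation}. Cambridge University Press, 1996.
\bibitem{Men} M. Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.} 33, 1986.
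\bibitem{OAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, github.com/openai/math, September 2026.
\bibitem{PP} M. Penrose and A. Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. Appl. Probab.} 28, 1996.
\bibitem{Tim} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\end{thebibliography}

\end{document}
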